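\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbf C}
\newcommand{\D}{\mathbf D}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathbf H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CD}{\mathcal D}
\newcommand{\Fd}{\mathfrak d}
\newcommand{\sfl}{\mathsf l}
\newcommand{\sfr}{\mathsf r}
\newcommand{\sfq}{\mathsf q}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\dpath}{d_{\mathrm{path}}}
\newcommand{\ddbl}{d_{\mathrm{dbl}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diam}{diam}

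\title[The chemical distance exponent of non-simple CLEs]{Bounds on the chemical distance exponent of non-simple conformal loop ensemble gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the scaling exponent $\alpha$ of the Miller--Yuan geodesic metric on the gasket of a conformal loop ensemble $\CLE_{\kappa'}$, $\kappa'\in(4,8)$. We prove that $\alpha\ge 1/2+3\kappa'/32$. In particular, the chemical distance exponent of critical site percolation on the triangular lattice is at least $17/16$. The proof transfers a distance function from random planar maps with large faces to a CLE on a Liouville quantum gravity surface, and then applies the KPZ relation. We also show that, for every $\kappa'\in(4,8)$, both of the bounds on $\alpha$ obtained by Miller and Yuan are strict.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

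\section{Introduction}

\subsection{Overview}

For $\kappa'\in(4,8)$, the conformal loop ensemble $\CLE_{\kappa'}$ \cite{She} is a random collection of loops which touch themselves and each other. Its gasket is the continuum model of a critical percolation or random-cluster model cluster. Building on \cite{AMY1,AMY2}, Miller and Yuan \cite{MY} proved that the gasket carries a canonical geodesic metric. This metric is unique up to a constant factor and is conformally covariant with an exponent $\alpha=\alpha(\kappa')$. They showed \cite[Theorem 1.5]{MY} that
\begin{equation}\label{eq:MY}
 \max(1,\ddbl)\le\alpha\le d_{\SLE},\qquad
 \ddbl=2-\frac{(12-\kappa')(4+\kappa')}{8\kappa'},\quad d_{\SLE}=1+\frac2{\kappa'} .
\end{equation}
By \cite{DMMY}, $\alpha(6)$ is the chemical distance exponent of critical percolation, whose determination is Problem 3.3 in \cite{Sch}. In this case \eqref{eq:MY} reads $1\le\alpha\le4/3$. These two inequalities are known to be strict \cite{AB,DHS}, but to our knowledge neither has been improved by an explicit amount.

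We prove an explicit lower bound on $\alpha$, equal to $17/16$ for percolation. We also exclude both endpoints in \eqref{eq:MY} for all $\kappa'\in(4,8)$.

\subsection{Setup}\label{se:setup}

We work in the setting of \cite[Section 1.4]{MY}. Let $\Gamma$ be a nested $\CLE_{\kappa'}$ in the unit disk $\D$. Let $\CL_0$ be its outermost loop around $0$, and condition on $\CL_0\cap\partial\D=\varnothing$. Let $\Upsilon^\circ$ be the set of points which are surrounded by $\CL_0$ but are neither on nor surrounded by another loop. A path is \emph{admissible} if it crosses no loop, and $\dpath(x,y)$ is the infimum of the Euclidean diameters of the admissible paths from $x$ to $y$. The \emph{gasket} $\Upsilon$ is the $\dpath$-completion of $\Upsilon^\circ$. It is compact \cite{AMY2} and projects continuously to the plane. We write $\Fd$ for the geodesic metric of \cite{MY} on $\Upsilon$, and $D$ for the component of $\CC\setminus\CL_0$ containing $0$, which is a Jordan domain.

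A \emph{strand} of an open set $U$ is an arc of a loop which has its endpoints on $\partial U$ and otherwise lies in $U$. If $U$ is a disk, we close a strand by an arc of $\partial U$. The strand \emph{separates} two points of $U$ if this closed curve has different winding numbers around them. A path in $U$ between two such points crosses the loop, and so is not admissible.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every $\kappa'\in(4,8)$, the exponent of the geodesic $\CLE_{\kappa'}$ metric satisfies
\[ \alpha\ \ge\ \alpha_*:=\frac12+\frac{3\kappa'}{32}. \]
\end{theorem}

We have $\alpha_*-\ddbl=(8-\kappa')(24+\kappa')/(32\kappa')>0$, and $\alpha_*>1$ exactly when $\kappa'>16/3$. As $\kappa'\uparrow8$, both $\alpha_*$ and $d_{\SLE}$ tend to $5/4$.

\begin{theorem}\label{thm:strict}
For every $\kappa'\in(4,8)$ we have $\max(1,\ddbl)<\alpha<d_{\SLE}$.
\end{theorem}

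Theorem \ref{thm:main} with $\kappa'=6$ and \cite[Corollaries 1.2 and 1.3]{DMMY} give the following.

\begin{corollary}
Consider critical site percolation on the triangular lattice. Conditionally on the existence of an open left-right crossing of an $n\times n$ rhombus, the expected length of the shortest one is at least $n^{17/16-o(1)}$. In the incipient infinite cluster, the chemical distance from $0$ to $\partial B(0,n)$ is almost surely at least $n^{17/16-o(1)}$.
\end{corollary}

We do not determine $\alpha$. Simulations give $\alpha(6)\approx1.1308$ \cite{ZYDZ}, so we do not expect Theorem \ref{thm:main} to be sharp.

\subsection{Relationship to other work}

\subsubsection{Critical percolation}
For percolation, $\alpha>1$ is due to Aizenman and Burchard \cite{AB}, and $\alpha<4/3$ is due to Damron, Hanson and Sosoe \cite{DHS}. Our proof of Theorem \ref{thm:strict} adapts the subdivision argument of the first paper and the idea of shortcuts from the second. Independence across scales for CLE \cite{AMY1,MY} takes the place of lattice independence.

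\subsubsection{Random planar maps}
Distances in Boltzmann maps with large faces are understood through the bijection of \cite{BDG}; see \cite{LGM,CMR}. Percolation clusters on random triangulations are maps of this kind \cite{BCM}. Miller, Sheffield and Werner \cite{MSW} showed that explorations of $\CLE_{\kappa'}$ on Liouville quantum gravity (LQG) produce the processes which arise from peeling these maps \cite{BBCK}. They suggested this as a route to scaling limits. Kammerer \cite{Kam} uses a correspondence of this type for distances between $\CLE_4$ loops. We use it to transfer a single function to the CLE, and do not need to identify the limiting metric spaces.

\subsubsection{Liouville quantum gravity}
The last step of our proof is the KPZ computation \cite{DS}. Comparisons of a similar kind are used in \cite{DG,GP} to deduce bounds for Liouville first passage percolation from the known distance exponent of uniform maps. Bounding a dimension from below by means of a non-constant regular function is a classical device; see \cite{BGH} for recent uses in random geometry.

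\subsection{Outline}

In Section \ref{se:explore} we put an independent LQG measure $\mu$ on $D$ and explore the loops as in \cite{MSW}. In Section \ref{se:labels} we run the same exploration on a Boltzmann map. Around each face of the map, the distance to a marked vertex is a random walk bridge. In the limit we obtain real \emph{labels} on the CLE loops which are almost $1/2$-H\"older with respect to quantum length.

Quantum length scales like $\mu^{\kappa'/8}$. We deduce in Section \ref{se:lower} that the labels seen in a ball $B$ form a set of measure at most about $\mu(B)^{\kappa'/16}$. For a ball of radius $r$, this quantity has mean of order $r^{\alpha_*}$. A winding number argument shows that the labels have the intermediate value property along admissible paths. A geodesic is independent of $\mu$ and is covered by about $r^{-\alpha}$ balls. Hence $\alpha<\alpha_*$ would force the labels to be locally constant, which they are not.

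Section \ref{se:strict} proves that $1<\alpha<d_{\SLE}$ and does not use LQG.

\section{Preliminaries}

Throughout, we set
\[ \kappa=\gamma^2=\frac{16}{\kappa'},\qquad a=1+\frac4{\kappa'}\in\Big(\frac32,2\Big),\qquad \xi(q)=\Big(2+\frac{\gamma^2}2\Big)q-\frac{\gamma^2}2q^2 . \]
Note that $\xi(\kappa'/16)=\alpha_*$. We write $A(z,r,r')$ for an open annulus and $A_{z,j}=A(z,2^{-j-1},2^{-j})$. Constants in almost sure statements may be random.

\subsection{Estimates for the CLE and its metric}

We use the following results of \cite{MY}, for $z,j$ with $B(z,2^{-j+4})\subseteq\D$.

\begin{enumerate}[(M1)]
\item Almost surely, for each $\delta>0$ there is $C$ with $C^{-1}\dpath^{\alpha+\delta}\le\Fd\le C\dpath^{\alpha-\delta}$ on $\Upsilon$. This is Proposition 1.9 there, combined with Borel--Cantelli.

\item The number of crossings of $A_{z,j}$ by $\CL_0$ and the loops inside it has superpolynomial tails, uniformly in $z,j$ (Lemma 3.6). So almost surely, for each $\delta>0$, each compact $K\subseteq\D$ and all small $r$, every $A(z,r,2r)$ with $z\in K$ is crossed at most $r^{-\delta}$ times.

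\item For each $b>1$ there are $M,C$ such that, for each $z$ and each finite set $I$ of scales, the following holds with probability at least $1-Ce^{-b|I|}$. For at least $9/10$ of the $j\in I$, any two points of $\Upsilon$ joined by an admissible path in $B(z,2^{-j})$ are at $\Fd$-distance at most $M2^{-j\alpha}$ (Proposition 3.1).

\item The internal metric $\Fd^U$ in an open set $U$ is a function of the loops and strands in $U$. This function is translation invariant and scale covariant with exponent $\alpha$ (Theorems 1.7 and 1.8).

\item Here $\Gamma$ is unconditioned. Explore the loops which meet the complement of $B(z,3\cdot2^{-j})$ until they hit $\overline B(z,2\cdot2^{-j})$. This defines a filtration $(\mathcal F_{z,j})_j$. Let $x_{z,j}$ be the rescaled unexplored domain, with its marked points and exterior link pattern. Given $\mathcal F_{z,j}$, the rescaled restriction of $\Gamma$ to $B(z,2^{-j})$ has a law $P_{x_{z,j}}$, and $x\mapsto P_x$ is continuous in total variation (Theorem 2.6 and Proposition 2.7). For each $b>1$ there are a compact set $\mathcal K$ and $C$ such that, with probability at least $1-Ce^{-b|I|}$, we have $x_{z,j}\in\mathcal K$ for at least $9/10$ of the $j\in I$ (Lemma 2.11 and the proof of Lemma 7.4). These facts originate in \cite{AMY1}.
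\end{enumerate}
Theorem \ref{thm:main} needs only (M1) and (M2).

\subsection{Liouville quantum gravity}

We refer to \cite{DMS,MSW} for background. On compact subsets of its domain, the field of a $\gamma$-quantum disk is the sum of a continuous function and a field whose law is absolutely continuous with respect to that of a Gaussian free field. For the latter, the $q$-th moment of the area of a ball of radius $r$ is $O(r^{\xi(q)})$ for each $q\le1$. Markov's inequality and Borel--Cantelli give two consequences for the area measure $\mu$ and a compact set $K$.
\begin{enumerate}[(Q1)]
\item Almost surely, $\mu(B(z,r))\ge r^C$ for all $z\in K$ and all small $r$.
\item Let $q\in(0,1)$, $\delta>0$, and let the points $(z_{j,i})_{j\ge1,\,i\le N_j}$ of $K$ be independent of the field. Almost surely, $\sum_i\mu(B(z_{j,i},3\cdot2^{-j}))^q\le N_j2^{-j(\xi(q)-\delta)}$ for all large $j$.
\end{enumerate}

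A \emph{generalized quantum disk} of length $\ell$ is built from an excursion of duration $\ell$ of a spectrally positive $\kappa'/4$-stable process. One forms the associated looptree and fills each of its loops with an independent quantum disk, called a \emph{bead}, whose boundary length is the corresponding jump. The time of the excursion parametrizes the boundary by \emph{generalized length}. The total area has finite mean $c\ell^{8/\kappa'}$.

\subsection{Boltzmann maps}\label{se:maps}

Give a rooted bipartite planar map the weight $\prod_f\sfq_{k_f}$, where $f$ runs over the inner faces and $2k_f$ is the degree of $f$. Let $W_m$ be the total weight of the maps whose root face has degree $2m$, with $W_0=1$. Let $M_m$ be such a map, sampled proportionally to its weight. By \cite[Section 2.1]{BC}, we can fix the weights so that, for some $c,g>0$,
\begin{equation}\label{eq:weights}
 \sfq_kg^{1-k}\sim ck^{-a},\qquad W_kg^{k+1}\sim\frac{c\,k^{-a}}{2\cos(\pi a)},\qquad
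 \sum_{k\ge1}\sfq_kg^{1-k}+2\sum_{k\ge0}W_kg^{k+1}=1 .
\end{equation}
By the formula for maps with two boundaries (see \cite{CF}), the expected number of inner faces of degree $2k$ in $M_m$ is
\[ \frac{\sfq_k}{W_m}\binom{2m}m\binom{2k-1}k\frac m{m+k}(4g)^{-m-k}\ \le\ C\,\frac{m^{a+1/2}k^{-a-1/2}}{m+k}. \]
Since $3/2<a<2$, it follows that
\begin{equation}\label{eq:F}
 F(m):=\E\sum_{f\in M_m}k_f^2\le Cm^2 .
\end{equation}

Choose a uniform vertex of $M_m$ and label each vertex by its graph distance to it. The bijection of \cite{BDG} turns the pointed map into a labelled tree, whose probability does not depend on its labels. So, given the unlabelled tree, the labels around each face of degree $2k$, including the root face, have the law of a simple random walk bridge with $2k$ steps, up to rotation and an additive constant.

\section{Exploring the gasket}\label{se:explore}

We first describe deterministically how an exploration glues curves together. This description will be applied both to positions and to labels.

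\subsection{Boundary systems}

A \emph{length process} is a c\`adl\`ag function $X=(L,R)\colon[0,\zeta)\to(0,\infty)^2$ with $L_0=R_0$ and $X_t\to(0,0)$ as $t\uparrow\zeta<\infty$. We require that $X_t-X_0$ is the absolutely convergent sum of the jumps up to time $t$, that $R$ is non-increasing, and that $L$ and $R$ never jump together.

\begin{definition}
A \emph{boundary system} over $X$, with values in a complete metric space $E$, consists of continuous curves $\sfr\colon[0,R_0]\to E$ and $\sfl_t\colon[0,L_t]\to E$, $t<\zeta$, such that:
\begin{enumerate}[(B1)]
\item $\sfl_0(0)=\sfr(0)$ and $\sfl_t(L_t)=\sfr(R_t)=:e(t)$, and $e$ is continuous;
\item $\sfl_s=\sfl_t$ on $[0,\inf_{[s,t]}L]$ whenever $s\le t$;
\item for each $\eps>0$, only finitely many of the curves $c_t=\sfl_t|_{[L_{t-},L_t]}$, where $L_t>L_{t-}$, have diameter larger than $\eps$.
\end{enumerate}
\end{definition}

Let $\partial_t$ be the closed curve which follows $\sfr$ from $R_t$ down to $0$ and then $\sfl_t$ from $0$ to $L_t$. We call $b=\partial_0$ the \emph{initial curve} and the $c_t$ the \emph{loops}. At a downward jump of $L$, the \emph{cut-off curve} is $\sfl_{t-}|_{[L_t,L_{t-}]}$; the left limit exists by the proof below. At a jump of $R$, it is $\sfr$ run from $R_{t-}$ down to $R_t$. All these curves are closed, by (B1). Two systems over the same $X$ together form a system with values in the product space.

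\begin{lemma}\label{le:system}
Every boundary system has the following properties.
\begin{enumerate}[(i)]
\item Each loop starts at a point of $b$. Each point of a cut-off curve lies on $b$ or on a loop.
\item Up to a Lebesgue null set, the parameter interval of $b$, or of a loop, is a countable union of intervals on each of which the curve is a piece of a cut-off curve.
\item Let $f$ be a uniformly continuous map from the union of $b$ and the loops to the unit circle. Denote the cut-off curves by $b_i$. Then, with finitely many non-zero terms,
\begin{equation}\label{eq:degree}
 \deg(f\circ b)+\sum_t\deg(f\circ c_t)=\sum_i\deg(f\circ b_i).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\le t$ and $\inf_{[s,t]}L<u\le L_t$, and put $\tau=\sup\{t'\le t:L_{t'}<u\}\in(s,t]$. Then $L_{\tau-}\le u\le L_\tau$, and $\sfl_t(u)=\sfl_\tau(u)$ by (B2). Hence
\begin{equation}\label{eq:origin}
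 \sfl_t(u)\text{ equals $e(\tau)$ or lies on $c_\tau$, for some }\tau\in(s,t].
\end{equation}
Since $c_\tau$ starts at $e(\tau)$, which lies on $\sfr$, the case $s=0$ gives (i).

The functions $R$ and $t\mapsto\inf_{[s,t]}L$ decrease to $0$ by jumps only. So each of them jumps over almost every level below its starting point. With (B2) this gives (ii).

For (iii), extend $e$ continuously to $\zeta$. Given $\eps$, choose $0=t_0<\dots<t_N=\zeta$ so that $e$ oscillates by less than $\eps$ on each $[t_i,t_{i+1}]$ and each loop of diameter larger than $\eps$ occurs at some $t_i$. For $t\in[t_i,t_{i+1})$, by \eqref{eq:origin}, the curve $\sfl_t$ agrees with $\sfl_{t_i}$ up to some level and afterwards stays within $2\eps$ of $e(t_i)$. Thus the family $(\sfl_t)$ is equicontinuous.

By (B2), the map $t\mapsto(\sfl_t(\cdot\wedge L_t),\sfr(\cdot\wedge R_t))$ is then c\`adl\`ag for the uniform distance. It is continuous wherever $X$ is, and tends to a constant as $t\uparrow\zeta$. Therefore $\deg(f\circ\partial_t)$ is an integer-valued c\`adl\`ag function which vanishes near $\zeta$. It changes by $\deg(f\circ c_t)$ when a loop is inserted and by $-\deg(f\circ b_i)$ when $b_i$ is cut off. This proves \eqref{eq:degree}.
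\end{proof}

\subsection{The exploration of a generalized quantum disk}

Take a generalized quantum disk of length $\ell$ with counterclockwise boundary curve $b$. Draw an independent non-nested $\CLE_{\kappa'}$ in each bead. Move at unit quantum speed along the right side of the chain of beads from $b(0)$ to the target $b(\ell/2)$, and reveal each loop when it is first touched. Regions which become disconnected from the target are cut off.

Let $L_t,R_t$ be the generalized lengths of the left and right boundaries of the remaining region. Parametrize these boundaries by generalized length, starting from the target. This gives curves $\sfl_t$ and $\sfr|_{[0,R_t]}$ which satisfy (B1) and (B2) by construction. The upward jumps of $L$ correspond to the revealed loops, and the downward jumps of $L$ and $R$ to the cut-off regions.

The next result is the totally asymmetric case of \cite[Sections 3--5]{MSW}; see also the account in \cite{HL}. Let $X'=(L',R')$ be a pair of independent strictly stable processes started from $\ell/2$, with L\'evy densities
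\[ 2\cos(\pi a)\,y^{-a}\mathbf 1_{y>0}+|y|^{-a}\mathbf 1_{y<0}\qquad\text{and}\qquad|y|^{-a}\mathbf 1_{y<0}. \]

\begin{theorem}[Miller--Sheffield--Werner]\label{thm:MSW}
The pair $X=(L,R)$ is a length process. After a linear change of time, the law of $X|_{[0,t]}$ on $\{t<\zeta\}$ has density
\begin{equation}\label{eq:density}
 \Big(\frac{\ell}{L'_t+R'_t}\Big)^a\,\mathbf 1\{L',R'>0\text{ on }[0,t]\}
\end{equation}
with respect to the law of $X'|_{[0,t]}$. Given $X$, the insides of the revealed loops and the cut-off regions, marked at their points of attachment, are independent generalized quantum disks whose lengths are the sizes of the jumps. The unrevealed loops form independent copies of $\CLE_{\kappa'}$ in the beads of the cut-off regions.
\end{theorem}

Let $\CD$ be a generalized quantum disk of length $2$, independent of $\Gamma$. Embed its bead of largest boundary length in $\D$, and map $\D$ onto $D$ by a conformal map determined by $\CL_0$. Let $\mu$ be the resulting area measure on $D$. Given $\CL_0$, the outermost loops of $\Gamma$ in $\overline D$ form a $\CLE_{\kappa'}$, which we use in this bead. In the other beads we sample independent ensembles. Until the end of Section \ref{se:lower}, ``loop'' refers to these non-nested ensembles.

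Explore $\CD$, then each cut-off region, and so on. We call these regions \emph{cells}, and $\CD$ has generation $0$. A loop has the generation of the cell whose exploration reveals it. Each cell $v$ has a length process $X^v$. Project $\CD$ onto $\overline D$ by collapsing each subtree attached to $D$ to its point of attachment. By the local finiteness of CLE, (B3) holds after this projection. So each cell carries a $\overline D$-valued boundary system.

\begin{lemma}\label{le:area}
The following hold almost surely.
\begin{enumerate}[(i)]
\item The total area of the cells of generation $j$ decays exponentially in $j$. In particular, every loop is eventually revealed.
\item For each $p\in(0,\kappa'/8)$ there is $C$ such that each arc of a loop which lies in a ball $B\subseteq D$ has generalized length at most $C\mu(B)^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, the expected area of the children of a cell is a fixed multiple of the expected area of the cell. The multiple is less than $1$ because the revealed loops enclose positive area. This gives (i).

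For (ii), let $\nu(\CL)$ be the length of $\CL$. Taking the expected area inside the loops shows that $\sum_\CL\nu(\CL)^{8/\kappa'}<\infty$. Fix $\delta>0$. For dyadic $s$, put $N=\lceil s^{-\delta}\rceil$. Call a parameter interval of length $s$ \emph{full} if it traces the entire boundary of a bead of area at least $(s/N)^{8/\kappa'}$.

For the unconditioned stable process, split the interval into $N$ equal parts. By independence and scaling, it fails to be full with probability at most $e^{-cN}$. On an interval of at most half its duration, a stable bridge has bounded density with respect to the unconditioned process, and the excursion is a cyclic shift of the bridge \cite{Cha}. We apply this to the inside of each loop. The number of dyadic intervals of length $s$ in all these bridges is at most $s^{-8/\kappa'}\sum_\CL\nu(\CL)^{8/\kappa'}$.

By Borel--Cantelli, for small $s$ every arc of length $8s$ therefore contains a full interval. If the arc lies in $B$, then so does the corresponding bead, and $\mu(B)\ge(s/N)^{8/\kappa'}$. As $\delta$ is arbitrary and the loop lengths are bounded, (ii) follows.
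\end{proof}

\section{Construction of the labels}\label{se:labels}

The aim of this section is the following statement.

\begin{proposition}\label{pr:labels}
Fix $\theta\in(0,1/2)$. Almost surely, there are real-valued boundary systems over the processes $X^v$ such that the initial curve of each child is the corresponding cut-off curve of its parent, and such that the following hold for some $C<\infty$ and $\rho<1$. Here $Z_\CL$ is the real-valued loop corresponding to $\CL$.
\begin{enumerate}[(i)]
\item $|Z_\CL(u)-Z_\CL(u')|\le C|u-u'|^\theta$ for all $\CL,u,u'$.
\item No $Z_\CL$ is constant.
\item For each cell of generation $j$, the values on its initial curve and on all loops contained in it lie in one interval of length $C\rho^j$.
\end{enumerate}
\end{proposition}

We call these values \emph{labels}. Only their existence will be used.

\subsection{The discrete exploration}

We explore $M_m$ by edge peeling \cite{BC}. The unexplored hole has a \emph{tip} and a \emph{target}, which split its boundary into $L$ edges on the left and $R$ edges on the right. Initially $L=R=m$. While $R\ge1$, we peel the edge to the right of the tip. If $L+R=2m'$, the possibilities are:
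\begin{itemize}
\item a new face of degree $2k$ is found, and $(L,R)$ changes by $(2k-1,-1)$; this has probability $\sfq_kW_{m'+k-1}/W_{m'}$;
\item the edge is glued to a left edge, a hole of perimeter $2k$ is cut off, and $(L,R)$ changes by $(-2k-1,-1)$;
\item the edge is glued to a right edge, a hole of perimeter $2k$ is cut off, and $(L,R)$ changes by $(0,-2k-2)$.
\end{itemize}
Each gluing which leaves $L,R\ge0$ has probability $W_kW_{m'-k-1}/W_{m'}$. When $R=0$, the remaining hole is cut off too.

Given the exploration, the cut-off holes are filled by independent Boltzmann maps. Iterating defines discrete cells and generations. The sequences of vertices along the left and right boundaries, read from the target, satisfy the identities in (B1) and (B2). The tip moves by at most one edge in each step.

Let $\sigma_i$ be the first time that $R\le2^{-i}R_0$. We say that length processes \emph{converge} if, for every $i$, the processes stopped at $\sigma_i$ converge in the Skorokhod topology.

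\begin{lemma}\label{le:conv}
Suppose $2m/n\to\ell>0$ as $n\to\infty$. Divide lengths by $n$ and time by a suitable constant times $n^{a-1}$. Then the length process of $M_m$ converges in law to the process $X$ of Theorem \ref{thm:MSW}.
\end{lemma}

\begin{proof}
Consider the random walk which makes the three types of steps with probabilities $\sfq_kg^{1-k}$, $W_kg^{k+1}$ and $W_kg^{k+1}$. By \eqref{eq:weights} it converges after rescaling to $X'$; no centring is needed because $a-1<1$. The exploration is the Doob transform of this walk by
\[ h(l,r)=W_{(l+r)/2}\,g^{(l+r)/2}\,\mathbf 1_{l,r\ge0}. \]
Couple the walks so that they converge almost surely. Almost surely $R'$ jumps strictly across the level $2^{-i}\ell/2$, and neither $R'_{\sigma_i}$ nor $\inf_{[0,\sigma_i]}L'$ is $0$. So the stopped walks converge. By \eqref{eq:weights}, the densities of the transforms at time $\sigma_i$ converge almost surely to \eqref{eq:density} evaluated at $\sigma_i$. All these densities have mean $1$; for the limit this holds because $\sigma_i<\zeta$. Scheff\'e's lemma concludes the proof.
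\end{proof}

\subsection{Distance estimates}

Give $M_n$ the labels of Section \ref{se:maps}. Divide labels by $\sqrt n$ and lengths by $n$, and interpolate linearly. Let $H_n$ be the largest $\theta$-H\"older constant of the labels around a face, including the root face. Let $O_n(i)$ be the smallest oscillation of the labels around a face with $k_f\ge n/i$.

\begin{lemma}\label{le:tight}
There is $\rho<1$ such that the sequences $H_n$, $1/O_n(i)$ for each $i$, and
\[ K_n=n^{-1/2}\sup_{j\ge0}\ \rho^{-j}\max_{v\text{ of generation }j}\diam(M^v) \]
are tight. Here $M^v$ is the map which fills the cell $v$, with its graph distance.
\end{lemma}

\begin{proof}
Let $p=2/(1/2-\theta)$. By Kolmogorov's criterion, the $\theta$-H\"older constant of a random walk bridge with $2k$ steps has $p$-th moment $O(k^2)$. So \eqref{eq:F} gives $\E H_n^p\le C$. By \eqref{eq:F} again, the expected number of faces with $k_f\ge n/i$ is $O(i^2)$. Since a Brownian bridge is not constant, a union bound shows that $1/O_n(i)$ is tight.

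The faces of generation $0$ contribute at least $cm^2$ to $F(m)$, for every $m\ge1$. For large $m$ this follows from Lemma \ref{le:conv}, and for bounded $m$ from the first peeling step. By \eqref{eq:F}, the children therefore contribute at most $\rho_0F(m)$, for some $\rho_0<1$. Write $2m_v$ for the perimeter of $v$. Iterating, and using $F(m)\asymp m^2$, we obtain in $M_n$
\begin{equation}\label{eq:decay}
 \E\sum_{v\text{ of generation }j}m_v^2+\E\sum_{f\text{ of generation }j}k_f^2\le C\rho_0^jn^2 .
\end{equation}
In particular, every face is eventually found.

Each inner face shares a vertex with the root face or with a face of an earlier generation. The diameter is at most twice the oscillation of the labels. Hence
\[ n^{-1/2}\diam(M_n)\le CH_n\Big(1+\sum_{j\ge0}\ \max_{f\text{ of generation }j}(k_f/n)^\theta\Big). \]
By \eqref{eq:decay}, the bracket is bounded in $L^{2/\theta}$. As $1/p+\theta/2=1/4$, H\"older's inequality gives $\E\diam(M_n)^4\le Cn^2$. Apply this to each $M^v$ and use \eqref{eq:decay}. With $\rho=\rho_0^{1/8}$ we get $\E K_n^4\le C\sum_j\rho_0^{j/2}<\infty$.
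\end{proof}

\subsection{Passing to the limit}

The next lemma is deterministic. Lengths, times and labels are rescaled as above.

\begin{lemma}\label{le:limit}
Suppose that the length processes of a sequence of discrete cells converge to $X=(L,R)$, and that $L$ has different infima on any two disjoint closed intervals with rational endpoints. Suppose that the labels on the initial boundaries converge uniformly to $b$, and that the labels around the faces have bounded $\theta$-H\"older constants. Then, along a subsequence, there is a real-valued boundary system over $X$ with initial curve $b$ whose loops and cut-off curves are the uniform limits of the corresponding discrete label functions.
\end{lemma}

\begin{proof}
Let $\omega$ be a common modulus of continuity for the labels on the initial boundaries and on the faces. Work up to a time $\sigma_i$. The label $e^n$ of the tip converges to $\sfr\circ R$ in the Skorokhod topology, and its steps are at most $n^{-1/2}$. So $e=\sfr\circ R$ is continuous. Moreover, the oscillation $\omega_n(\eps)$ of $e^n$ over time intervals of length $\eps$ satisfies $\lim_{\eps\to0}\limsup_n\omega_n(\eps)=0$.

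\emph{Step 1. Near-minima.} For each $\eps>0$ there is $\delta>0$ such that, for large $n$, there are no times $s_0<s_1<s_2<s_3$ with gaps at least $\eps$ at all of which $L^n\le\delta+\min_{[s_0,s_3]}L^n$. Otherwise, pass to a limit with $\delta\to0$. Small rational intervals around the limits of $s_1$ and $s_2$ would then have the same infimum of $L$.

\emph{Step 2. Equicontinuity.} We claim that for large $n$ and all $t$,
\begin{equation}\label{eq:equi}
 |\sfl^n_t(u)-\sfl^n_t(u')|\le4\omega(\delta)+3\omega_n(\eps)\qquad\text{if }u<u'\le u+\delta .
\end{equation}
We drop the superscript $n$ and consider discrete times only. Let $\tau(t,u)$ be the last time before $t$ at which $L<u$, or $-\infty$ if there is none. If $\tau=\tau(t,u)=-\infty$, then $\sfl_t(u)$ is the label of a point of the initial boundary. Otherwise it is the label of a point of the face found just after time $\tau$, at distance $u-L_\tau$ along that face from the tip. So
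\begin{equation}\label{eq:face}
 |\sfl_t(u)-e(\tau)|\le\omega(u-L_\tau).
\end{equation}

If $\tau(t,u)=\tau(t,u')$, the left side of \eqref{eq:equi} is at most $\omega(\delta)$. Otherwise, put $s'=\tau(t,u')$, and let $s_0$ minimize $L$ over the times in $(\tau(t,u),s']$. Then $u\le L_{s_0}\le L_{s'}<u'$. Also $\tau(t,L_{s_0})=\tau(t,u)$ and $\sfl_t(L_{s_0})=e(s_0)$. Hence
\[ |\sfl_t(u)-e(s_0)|\le\omega(\delta),\qquad|\sfl_t(u')-e(s')|\le\omega(\delta). \]
As long as $s_k+\eps\le s'$, let $s_{k+1}$ minimize $L$ over $[s_k+\eps,s']$. Then $L_{s_k}\le L_{s_{k+1}}<u'$. If $L_{s_{k+1}}=L_{s_k}$, then $e(s_{k+1})=e(s_k)$ by (B2). If not, $\tau(s_{k+1},L_{s_{k+1}})$ lies in $[s_k,s_k+\eps)$, and \eqref{eq:face} gives
\[ |e(s_{k+1})-e(s_k)|\le\omega(\delta)+\omega_n(\eps). \]
By Step 1, $s_3$ is never defined. The last $s_k$ is within $\eps$ of $s'$. Adding the bounds proves \eqref{eq:equi}.

\emph{Step 3. The limit.} Change time so that $X^n\to X$ uniformly on compact subsets of $[0,\zeta)$. By \eqref{eq:equi}, Arzel\`a--Ascoli and a diagonal argument, along a subsequence $\sfl^n_t(\cdot\wedge L^n_t)$ converges uniformly for each $t$ which is rational or a jump time of $X$. By (B2) and \eqref{eq:equi}, these functions at two times are uniformly close if $L^n$ oscillates little between those times. So they converge for all $t$, locally uniformly in $t$. This gives the convergence of the loops and cut-off curves, as well as (B1) and (B2). Finally, (B3) follows from the H\"older bound, since only finitely many jumps of $L$ exceed a given size.
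\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:labels}]
Index the jumps of a length process by the interval $(\sigma_{i-1},\sigma_i]$ containing them and by their rank in size. In the continuum these sizes are almost surely distinct. In both settings, the children of a cell are conditionally independent given its length process. So Lemma \ref{le:conv} and induction on the generation show that the family of length processes in $M_n$ converges in law to $(X^v)_v$, in the product topology.

By Lemma \ref{le:tight} and Skorokhod's theorem, we can couple a subsequence of the labelled maps with $(\CD,\Gamma)$ so that this convergence is almost sure, and so that $H_n$, $K_n$ and each $1/O_n(i)$ have finite limits. Fix an outcome. The condition on infima in Lemma \ref{le:limit} holds for a stable process, and hence for every $X^v$ by \eqref{eq:density}.

Along a further subsequence, the labels on the root face converge uniformly. Apply Lemma \ref{le:limit} to the first cell, then to its children, and so on, and take a diagonal subsequence. Properties (i), (ii) and (iii) follow from the bounds on $H_n$, $1/O_n(i)$ and $K_n$, respectively. For (iii) we use that the labels of two vertices of a cell differ by at most $n^{-1/2}\diam(M^v)$.
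\end{proof}

\section{The explicit lower bound}\label{se:lower}

Fix $\theta<1/2$ and $p<\kappa'/8$, and put $q=\theta p$. Pair the positions with the labels of Proposition \ref{pr:labels}. Each cell $v$ then carries a boundary system with values in $\overline D\times\R$, whose initial curve we denote by $b_v$. For open $U\subseteq D$, let $\Lambda(U)$ be the closure of the set of labels of the loop points in $U$. We write $|\Lambda(U)|$ for its Lebesgue measure.

We first bound $|\Lambda(U)|$, and then show that it controls the change of the labels along admissible paths.

\begin{lemma}\label{le:cover}
Almost surely, for each $\delta>0$, each compact $K\subseteq D$ and all small $r$,
\[ |\Lambda(B(z,r))|\le r^{-\delta}\mu(B(z,3r))^q\qquad\text{for all }z\in K. \]
\end{lemma}

\begin{proof}
Let $j=\lceil(\log r)^2\rceil$ and $m=\mu(B(z,3r))^q$. By Lemma \ref{le:area}(ii) and Proposition \ref{pr:labels}(i), the labels oscillate by at most $Cm$ on each arc of a loop in $B(z,3r)$.

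Take a loop point in $B(z,r)$. Suppose first that its loop has generation at least $j$. Then the point lies in the closure of a bead of a cell $v$ of generation $j$. By Lemma \ref{le:area}(i) and (Q1), this bead does not contain $B(z,r)$. So its boundary, which is traced by $b_v$, meets $B(z,r)$. By Lemma \ref{le:system}(i), applied repeatedly, such a point of $b_v$ has the same position and label as a point of a loop of generation less than $j$. (It cannot come from the boundary of $\CD$, which projects to $\partial D$.) By Proposition \ref{pr:labels}(iii) and (Q1), passing to this point changes the label by at most $C\rho^j\le m$. We may thus assume that the generation is less than $j$.

Follow the loop to its starting point. By Lemma \ref{le:system}(i), this has the same position and label as a point of a loop of an earlier generation, or of the boundary of $\CD$. Continue in this way until the path leaves $B(z,2r)$. We obtain a continuous labelled path made of at most $j$ arcs, so its labels oscillate by at most $Cjm$.

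One of these arcs has diameter at least $r/j$. It therefore crosses one of $O(j^2)$ fixed annuli with radii comparable to $r/j$. By (M2), these annuli have at most $r^{-\delta/2}$ crossings in total. Choose one label on each crossing. Then $\Lambda(B(z,r))$ lies within distance $Cjm$ of at most $r^{-\delta/2}$ values, which proves the lemma.
\end{proof}

Let $S$ be a countable $\dpath$-dense subset of $\Upsilon^\circ\cap D$, chosen as a function of $\Gamma$. Loop points accumulate at each $x\in S$. Let $Z(x)$ be any limit of the labels of a sequence of loop points tending to $x$. Since $x$ lies on no loop, local finiteness implies that the loops in this sequence shrink to $x$.

\begin{lemma}\label{le:ivt}
Let $U$ be a disk with $\overline U\subseteq D$. If $x,x'\in S$ are joined by an admissible path in $U$, then $\Lambda(U)$ contains the interval between $Z(x)$ and $Z(x')$.
\end{lemma}

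\begin{proof}
Suppose that $Z(x')<\lambda<Z(x)$ and that $\Lambda(U)$ misses $(\lambda-\eps,\lambda+\eps)$. Call a label \emph{high} if it exceeds $\lambda$, and \emph{low} otherwise. Each loop or strand in $U$ is entirely high or entirely low.

No strand of $U$ separates $x$ from $x'$, and small disks around $x$ and $x'$ meet no strand. In these disks, choose a high loop $\CL$ and a low loop $\CL'$, respectively, and points $y,y'$ which they surround. Then no strand separates $y$ from $y'$. Both points are at positive distance from the union of all loops.

The argument of $(w-y)/(w-y')$ is single-valued off the segment $[y,y']$. Multiplying it by a cutoff function, we obtain a continuous map $\phi$ from $\CC\setminus\{y,y'\}$ to the unit circle with two properties. It equals $1$ outside a compact subset of $U$. Its degree along a closed curve is the winding number around $y$ minus the winding number around $y'$. Define
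\[ f(w,u)=\begin{cases}\phi(w),&u>\lambda,\\ 1,&u\le\lambda.\end{cases} \]
Because of the gap in $\Lambda(U)$, the map $f$ is uniformly continuous on the union of the labelled loops and $b_\CD$.

We compute its degrees. On $b_\CD$ we have $f=1$. On a loop not contained in $U$, the degree is a sum over its high strands. Each term vanishes, since no strand separates $y$ from $y'$. On a loop contained in $U$, the degree is $0$ unless the loop is high and surrounds $y$ or $y'$. Thus the degree is $\pm1$ on $\CL$ and $0$ on every other loop.

Now take $j$ larger than the generations of $\CL$ and $\CL'$, and such that $C\rho^j<\eps$. Let $v$ be a cell of generation $j$. By Proposition \ref{pr:labels}(iii), the points of $b_v$ in $U$ are all high or all low. So $f\circ b_v$ is either constant or equal to $\phi$ along the boundary of $v$. This boundary winds only around points in the beads of $v$. The points $y,y'$ lie inside loops which have already been revealed, so they are not in $v$. Hence $\deg(f\circ b_v)=0$.

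Apply \eqref{eq:degree} to the cells of generations $j-1,\dots,0$ in turn. It shows that the degrees of $f$ on $b_\CD$ and on the loops of generation less than $j$ add up to $0$. But they add up to $\pm1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\alpha<\alpha_*=\xi(\kappa'/16)$. Choose $\theta$, $p$ and $\delta>0$ with $\xi(q)>\alpha+3\delta$.

\emph{Step 1. $Z$ is locally constant.} Let $x,x'\in S$ be joined by a geodesic which stays in a compact subset of $D$. Let $r$ be small and dyadic. Subdivide the geodesic and approximate the division points by points of $S$. By (M1), we obtain $x=x_0,\dots,x_N=x'$ in $S$ with $N\le Cr^{-\alpha-\delta}$ and $\dpath(x_i,x_{i+1})<r$. These points can be chosen as functions of $\Gamma$, so they are independent of the field of $\CD$. By Lemma \ref{le:ivt}, Lemma \ref{le:cover} and (Q2), almost surely
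\[ |Z(x)-Z(x')|\le\sum_{i<N}|\Lambda(B(x_i,r))|\le r^{-\delta}\sum_{i<N}\mu(B(x_i,3r))^q\le Cr^{\xi(q)-\alpha-3\delta} \]
for all small dyadic $r$. Hence $Z(x)=Z(x')$.

By (M1), each point of $\Upsilon$ which projects into $D$ has a neighbourhood in which this applies to all pairs of points of $S$. Since $\Upsilon$ is compact, $Z(S\cap K)$ is finite for every compact $K\subseteq D$.

\emph{Step 2. $Z$ takes infinitely many values.} Let $\CL\subseteq D$ be a loop and let $K\subseteq D$ be a compact neighbourhood of it. Let $j$ exceed the generation of $\CL$. By Lemma \ref{le:system}(ii), for almost every $u$ the point $(\CL(u),Z_\CL(u))$ lies on $b_v$ for some cell $v$ of generation $j$. The boundaries of the beads of $v$ are dense in the boundary of $v$. Moreover, the gasket points inside a bead accumulate at each point of its boundary. So some $x\in S\cap K$ lies in a bead of $v$.

All small loops near $x$ are contained in $v$, whence $|Z(x)-Z_\CL(u)|\le C\rho^j$. Letting $j\to\infty$, we see that the closure of $Z(S\cap K)$ contains the range of $Z_\CL$. By Proposition \ref{pr:labels}(ii), this range is a non-degenerate interval. This contradicts Step 1.
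\end{proof}

\section{The inequalities are strict}\label{se:strict}

Since $\alpha_*>\ddbl$, Theorem \ref{thm:strict} follows from Theorem \ref{thm:main} and the next two propositions.

\begin{proposition}\label{pr:one}
We have $\alpha>1$.
\end{proposition}

\begin{proposition}\label{pr:sle}
We have $\alpha<d_{\SLE}$.
\end{proposition}

Both proofs find a definite gain in the triangle inequality along a path, at a positive fraction of scales. The first concerns the Euclidean metric along a geodesic, and the second concerns $\Fd$ along $\partial D$.

\subsection{Good scales and subdivision}

Let $\Gamma_{z,j}$ be the restriction of $\Gamma$ to $A_{z,j}$, translated and rescaled to $A=A(0,1/2,1)$. Lemmas \ref{le:scales} and \ref{le:lines} are proved for the unconditioned $\Gamma$. Their conclusions are almost sure, so they survive the conditioning in Section \ref{se:setup}.

\begin{lemma}\label{le:scales}
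Let $E_1\subseteq E_2\subseteq\cdots$ be measurable sets of configurations such that $\Gamma_{z,j}\in\bigcup_mE_m$ almost surely, for all $z,j$. Then there is $m$ such that the following holds almost surely. For each compact $K\subseteq\D$, all large $J$ and all $z\in K\cap2^{-2J}\Z^2$, we have $\Gamma_{z,j}\in E_m$ for all but at most $J/6$ of the scales $j\le J$.
\end{lemma}

\begin{proof}
Take $\mathcal K$ from (M5) with $b=4$. The set $\mathcal K_0=\{x\in\mathcal K:P_x[\bigcup_mE_m]=1\}$ is compact, and almost surely $x_{z,j}\notin\mathcal K\setminus\mathcal K_0$. Given $\eps$, Dini's theorem gives $m$ with $P_x[E_m^c]\le\eps$ on $\mathcal K_0$.

Since $\Gamma_{z,j}$ is $\mathcal F_{z,j+3}$-measurable, the probability that more than $J/20$ scales have both $x_{z,j}\in\mathcal K$ and $\Gamma_{z,j}\notin E_m$ is at most $2^J\eps^{J/60}$. This is at most $e^{-4J}$ for small $\eps$. A union bound over the $O(2^{4J})$ points and Borel--Cantelli conclude the proof.
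\end{proof}

Let $P\colon[0,1]\to\CC$ be a non-constant path, and let $\Delta$ be a pseudometric on $[0,1]$ with $\Delta(0,1)>0$. Fix an even $k\ge100$ and $c>0$, and put $r_i=2^{-ki}$. An \emph{$i$-piece} is an interval $[s,s']$ with $r_i\le\diam P[s,s']\le2r_i$. It is \emph{bent} if it has a subdivision $s=u_0<\dots<u_N=s'$ with
\[ \diam P[u_{l-1},u_l]\ge r_{i+1}\ \text{ for all }l,\qquad\sum_l\Delta(u_{l-1},u_l)\ge(1+c)\Delta(s,s'). \]

\begin{lemma}\label{le:bent}
Suppose that, for all large $n$ and all $t$, there are at least $n/2$ indices $i\le n$ for which every $i$-piece containing $t$ is bent. Then for large $n$ there is a partition of $[0,1]$ into $n$-pieces $[s,s']$ with $\sum\Delta(s,s')\ge C^{-1}(1+c)^{n/2}$.
\end{lemma}

\begin{proof}
An interval whose image has diameter at least $r_i$ can be partitioned into $i$-pieces: cut off pieces of diameter $r_i$, and merge the remainder with the last one. Starting from a fixed level, build nested partitions into $i$-pieces, first using the given subdivision of each bent piece. Weight each piece by $(1+c)^{-N}$, where $N$ is its number of bent strict ancestors. By the triangle inequality, the weighted sum of $\Delta$ does not decrease from one level to the next. At level $n$ we have $N\ge n/2-O(1)$ for every piece.
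\end{proof}

We will combine the two lemmas as follows. Put $J=kn$ and let $z\in2^{-2J}\Z^2$ be closest to $P(t)$. Call $i\le n$ \emph{good} if $\Gamma_{z,j}\in E_m$ for some $j\in[ki+2,ki+k/2]$. By Lemma \ref{le:scales}, at most $0.35n$ indices are not good when $n$ is large. Every $i$-piece containing $t$ crosses $A_{z,j}$ for all such $j$. We always discard boundedly many small $i$, so that $\CL_0\not\subseteq A_{z,j}$.

\subsection{The lower bound}

\begin{lemma}\label{le:lines}
Almost surely, every line segment in $\D$ contains points surrounded by arbitrarily small loops of $\Gamma$.
\end{lemma}

\begin{proof}
Fix disks $B_i=B(z_i,2^{-j})$, $i\le N$, such that the concentric disks $16B_i$ are disjoint and lie in $\D$. We claim that the joint law of the restrictions of $\Gamma$ to the $B_i$ is absolutely continuous with respect to the product of the marginals. Indeed, a null set for the first marginal is $P_x$-null for almost every value $x$ of $x_{z_1,j}$. By continuity, it is $P_x$-null for every $x$ in the support of $x_{z_1,j}$. The other restrictions are $\mathcal F_{z_1,j}$-measurable, so the claim follows by induction.

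For $w\in\frac12B_i$, the probability that no loop in $B_i$ surrounds $B(w,\eps)$ is $O(\eps^\beta)$, where $\beta>0$ depends only on $\kappa'$ \cite[Section 3]{MWW}. Call a line \emph{exceptional} if it meets each $\frac14B_i$ and, for each $i$, none of its points is surrounded by a loop in $B_i$. Discretize the lines into $O(\eps^{-2})$ classes. Under the product law, an exceptional line exists with probability $O(\eps^{N\beta-2})$. So if $N\beta>2$, there is almost surely none. Now let the disks range over all choices with rational centres.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:one}]
Let $E_m$ be the event that every radial segment of $A$ has a point $w$ such that $B(w,1/m)$ is surrounded by a loop in $A$. By Lemma \ref{le:lines} and compactness, Lemma \ref{le:scales} applies. Let $P$ be a geodesic between two points of $\Upsilon^\circ$, let $\Delta(s,s')=|P(s)-P(s')|$, and take $c=4^{-k}$.

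Let $i$ be good, with scale $j$. Suppose that an $i$-piece containing $t$ is not bent. Each of its points is then within $r_{i+1}$ of an endpoint, or lies in an ellipse of width $O(\sqrt c\,r_i)$ with the endpoints as foci. So the piece stays within $O(2^{-k}r_i)$ of a line through $z$. Hence it passes within $O(2^{-k}r_i)$ of every point of some radial segment of $A_{z,j}$. For large $k$ this distance is less than $2^{-j}/m$. The piece then enters a ball surrounded by a loop other than $\CL_0$, which is impossible for a path in $\Upsilon$.

Thus Lemma \ref{le:bent} gives at least $C^{-1}(1+c)^{n/2}r_n^{-1}$ disjoint $n$-pieces. By (M1), each has $\Fd$-length at least $C^{-1}r_n^{\alpha+\delta}$. Since $P$ has finite length, $\alpha\ge1+\log_2(1+c)/(2k)$.
\end{proof}

\subsection{The upper bound}

We view $\partial D$, approached from inside $D$, as a path in $\Upsilon$. By SLE duality \cite{MS1,MS4}, it contains an arc $P$ which is a conformal image of a curve whose law is absolutely continuous with respect to that of a segment of chordal $\SLE_\kappa$. Such a segment has finite $p$-variation for $p>d_{\SLE}$ \cite{Wer}. So for each $\delta>0$,
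\begin{equation}\label{eq:var}
 P\text{ has }O(r^{-d_{\SLE}-\delta})\text{ disjoint subarcs of diameter at least }r.
\end{equation}

\begin{lemma}\label{le:fjord}
Almost surely, every subarc of $P$ contains points $u,v,w$, in this order, with $\Fd(u,w)<\Fd(u,v)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Narrow necks.} We show that there is $\beta>0$ such that each subarc has, for arbitrarily small $\eps$, points $u,v,w$ in this order with the following properties: $|u-v|\ge\eps^{1-\beta}$, and $u,w$ are joined by a crosscut of $D$ of diameter at most $\eps$. This is a local property. By reflection symmetry it suffices to prove it for the right side of a chordal $\SLE_\kappa$ curve $\eta$ in $\HH$.

Let $f_t\colon\HH\to\HH\setminus\eta[0,t]$ be the centred inverse Loewner map. It is H\"older on bounded sets \cite[Theorem 5.2]{RS}. So we can fix $x>0$, constants $C,c_1>0$ and a compact $K_0\subseteq\HH$ such that the following holds with positive probability. The point $f_1(x)$ lies on the right side of $\eta[0,1]$; both $f_1(x)$ and $\eta(1)$ lie in $K_0$, at distance at least $1/C$; and $f_1$ is $c_1$-H\"older with constant $C$ near $x$.

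The curve $f_1^{-1}(\eta(1+\cdot))$ hits $B(x,\eps_0)$ within a fixed time with probability at least $\eps_0^{C}$ \cite[Theorem 3.1]{MW}. Apply $f_1$ to the segment from the hitting point to $x$. This gives an arc of diameter $O(\eps_0^{c_1})$ near $f_1(x)$ which, together with $\eta$, encloses the right side of $\eta(1)$.

A given time interval contains of order $y^{-2}$ independent copies of this experiment, rescaled by $y$. Take $\eps_0=y^{1/C}$. With probability tending to $1$ as $y\to0$, one copy succeeds, say the one starting at time $t$. Map it by $f_t(y\,\cdot)$, and let $d$ be the distance between the images of the arc and of $\eta(1)$. By Koebe distortion, the image of the arc has diameter $O(y^{c_1/C}d)$. Also $d\gtrsim y|f_t'(iy)|\gtrsim y^2$. Some subarc of the image is a crosscut of the domain to the right of $\eta$ which cuts off the image of $\eta(1)$. This proves the claim.

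\emph{Step 2. Crossing a neck.} Condition on $\CL_0$, and take such $u,v,w$ and a crosscut $\sigma$. Put $\eps'=\eps^{1-\beta/2}$. The branch from $u$ to $w$ of the exploration tree of the CLE in $D$ is admissible and is an $\SLE_{\kappa'}(\kappa'-6)$ \cite{She}. To leave $B(u,2\eps')$, it must hit an arc of $D\cap\partial B(u,\eps')$ which borders the component of $D\cap B(u,\eps')$ containing $\sigma$ and cuts off a point outside $B(u,2\eps')$. Different such arcs give different crossings of $A(u,\eps',2\eps')$ by $\CL_0$. So there are at most $\eps^{-o(1)}$ of them, by (M2).

Each of these arcs is at extremal distance at least $(2\pi)^{-1}\log(\eps'/\eps)$ from $\sigma$. Map $(D,u,w)$ to $(\HH,0,\infty)$. The diameter of the arc, divided by its distance to $0$, is then at most a positive power of $\eps$. By the boundary estimates for $\SLE_{\kappa'}(\rho)$ \cite[Section 3]{MW}, so is the probability that it is hit.

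Hence $\dpath(u,w)\le4\eps'$ with conditional probability tending to $1$. Almost surely this occurs for arbitrarily small $\eps$. Since $\dpath(u,v)\ge\eps^{1-\beta}$, the lemma follows from (M1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:sle}]
Let $A'=A(0,5/8,7/8)$. A configuration in $A$ has finitely many strands which meet $\overline{A'}$. Remove some of these from $A'$, and let $O$ be a component of what remains. A \emph{candidate} is a component of $\partial O\cap A'$ which is a simple arc crossing $A'$ and which, approached from $O$, is a path in a gasket. By local connectedness there are finitely many candidates. In the configuration $\Gamma_{z,j}$, each crossing of $A'$ by the rescaled $P$ is one of them.

An \emph{$m$-shortcut} on a candidate consists of points $u,v,w$ on it, in this order, such that
\[ |u-v|,\ |v-w|\ge1/m,\qquad\Fd^A(u,v)+\Fd^A(v,w)\ge\Fd^A(u,w)+1/m, \]
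and such that $\Fd^A(u,v)$ and $\Fd^A(v,w)$ are smaller than the $\Fd^A$-distance from $v$ to $\partial A$. By this last condition, the displayed inequality also holds for the unrestricted metric. By Lemma \ref{le:fjord}, applied to a short subarc, each candidate coming from $P$ has an $m$-shortcut for some $m$.

Let $E_m$ be the event that every candidate which has an $m'$-shortcut for some $m'$ has an $m$-shortcut. By (M4), this is an event for $\Gamma_{z,j}$. As there are finitely many candidates, Lemma \ref{le:scales} applies and gives $m$. Take $M$ from (M3) with $b=4$. Choose $k$ with $2^{k/2}\ge8m$, let $\Delta(s,s')=\Fd(P(s),P(s'))$, and set $c=2^{-2k\alpha}/(Mm)$.

By (M3), a union bound and Borel--Cantelli, the following holds for large $n$ and every $t$. For all but $0.11n$ indices $i\le n$, the bound in (M3) holds at $z$ for some scale in $[k(i-1),ki-2]$. At least $n/2$ indices have this property and are good.

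Let $i$ be such an index, with good scale $j$, and let $[s,s']$ be an $i$-piece containing $t$. Its image lies in $B(z,4r_i)$, so $\Delta(s,s')\le M2^{-k(i-1)\alpha}$. It crosses $A_{z,j}$, so it contains a candidate with an $m$-shortcut. Subdivide it at $u,v,w$. The four parts have diameter at least $2^{-j}/(8m)\ge r_{i+1}$, and their $\Delta$-sum is at least
\[ \Delta(s,s')+2^{-j\alpha}/m\ge(1+c)\Delta(s,s'). \]
So the piece is bent.

Lemma \ref{le:bent}, (M1) and \eqref{eq:var} now give $(1+c)^{n/2}\le Cr_n^{\alpha-d_{\SLE}-2\delta}$ for every $\delta>0$. Hence $\alpha\le d_{\SLE}-\log_2(1+c)/(2k)$.
\end{proof}

\end{document}
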